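\documentclass[11pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\SEP}{SEP}
\newcommand{\NP}{\mathrm{NP}}

\title{The Hardness of Separating Comb Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that it is $\NP$-complete to decide whether a point of the subtour polytope of the symmetric traveling salesman problem violates a comb inequality, even if the point is half-integral. The proof turns each family of finitely many subsets of a binary vector space into a half-integral point whose violated combs correspond bijectively to the \emph{cyclic transversals} of the family. We further show that it is $\NP$-hard to distinguish points that violate a comb inequality almost maximally from points that satisfy all $\{0,\frac12\}$-cuts of the subtour polytope. In particular, separating domino-parity inequalities is $\NP$-hard as well, and so is linear optimization over each of the three corresponding relaxations.
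\end{abstract}

\section{Introduction}

This paper determines the complexity of separating the comb inequalities of the symmetric traveling salesman problem. We work in the complete graph $(V,E)$ on $n$ nodes. For $S\subseteq V$, the sets $\delta(S)$ and $E[S]$ consist of the edges with exactly one end and with both ends in $S$, respectively. For $x\in\R^E$ and $F\subseteq E$ we write $x(F)=\sum_{e\in F}x_e$.

\begin{definition}
The \emph{subtour polytope} $\SEP(n)$ is the set of all $x\in\R^E_{\ge0}$ that satisfy the \emph{degree equations} $x(\delta(v))=2$ for $v\in V$ and the inequalities $x(\delta(S))\ge2$ for $\varnothing\ne S\subsetneq V$. A set $S$ with $x(\delta(S))=2$ is \emph{tight} for $x$. A \emph{comb} consists of a \emph{handle} $H\subseteq V$ and an odd number $t\ge3$ of pairwise disjoint \emph{teeth} $T_1,\dots,T_t\subseteq V$, each of which meets both $H$ and $V\setminus H$. Its \emph{comb inequality} is
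\begin{equation}\label{eq:comb}
  x(\delta(H))+\sum_{i=1}^t x(\delta(T_i))\ \ge\ 3t+1\,.
\end{equation}
Combs that differ only by complementing the handle are identified. The \emph{comb separation problem} asks whether a given rational point of $\SEP(n)$ violates some comb inequality.
\end{definition}

On $\SEP(n)$ the left-hand side of~\eqref{eq:comb} is at least $3t$ (see Example~\ref{ex:comb}). If it equals $3t$, the comb is called \emph{maximally violated}.

\begin{example}
Give the value $\frac12$ to the edges of two disjoint triangles and the value $1$ to the edges of a perfect matching between them. This defines a point of $\SEP(6)$. The comb that has one triangle as its handle and the three matching edges as its teeth is maximally violated.
\end{example}

Comb inequalities go back to Chv\'atal~\cite{Chvatal} and to Gr\"otschel and Padberg~\cite{GP}, who proved that they define facets of the traveling salesman polytope. They are among the main cutting planes in exact codes for the problem~\cite{ABCCbook}. Whether they can be separated in polynomial time is a long-standing question, stated as open, e.g., in~\cite{Letchford,FLL}.

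A number of partial answers are known, all of them algorithms. Polynomial time suffices for teeth of size two~\cite{PR}, for a fixed number of teeth~\cite{Carr}, and for a class containing the combs in which every tooth has a single node on one side of the handle~\cite{FLL}. Applegate, Bixby, Chv\'atal, and Cook~\cite{ABCC} search heuristically for maximally violated combs among the solutions of a linear system over $\F$. Fleischer and Tardos~\cite{FT} find a violated comb whenever the support graph is planar and a maximally violated comb exists. Letchford~\cite{Letchford} separates the larger class of \emph{domino-parity inequalities} for planar support graphs. Caprara, Fischetti, and Letchford~\cite{CFL} find a maximally violated member, if there is one, in the still larger class of \emph{$\{0,\frac12\}$-cuts}. Separating $\{0,\frac12\}$-cuts is $\NP$-hard when the underlying system of inequalities is part of the input~\cite{CF}, but this has no consequence for the particular system that describes $\SEP(n)$. We are not aware of an earlier hardness result for any of the three classes.

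We state our reductions in terms of the following concept of Frede, Kaibel, and Merkert~\cite{FKM}.

\begin{definition}[\cite{FKM}]
A \emph{block configuration} of \emph{length} $\ell\ge2$ is a sequence $\B=(\B(1),\dots,\B(\ell))$ of non-empty subsets of $\F^d$, its \emph{blocks}. Its \emph{size} is $\sum_i|\B(i)|$. A \emph{cyclic transversal} picks one vector from each block in such a way that the picked vectors add up to zero.
\end{definition}

The point of view in~\cite{FKM} is that picking one element per block is expressive enough to encode satisfiability, even though the only condition that ties the blocks together is linear over $\F$. There, cyclic transversals are the vertices of a polytope. Here they will be inequalities. The parity conditions behind a comb supply the linear condition, and the disjointness of the teeth supplies the restriction to one element per block.

After collecting some facts on parity arguments for tours (Section~\ref{sec:parity}) and rewriting block configurations as systems of very simple equations (Section~\ref{sec:difference}), we obtain our two main results. The first is that the cyclic transversals of every block configuration can be realized as the violated combs of a half-integral point, which makes comb separation $\NP$-complete (Section~\ref{sec:combs}). The second is that hardness extends to every class of inequalities between the combs and the $\{0,\frac12\}$-cuts, even if one only has to detect almost maximal violation (Section~\ref{sec:beyond}).

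\section{Parity cuts}\label{sec:parity}

For $\varnothing\ne S\subsetneq V$ and a point $x$ that satisfies the degree equations we put
\[
  \sigma_x(S)=|S|-1-x(E[S])=\tfrac12\bigl(x(\delta(S))-2\bigr)\,.
\]
On $\SEP(n)$ this quantity is nonnegative, and it vanishes exactly for the tight sets. A \emph{tour} is the incidence vector of a Hamiltonian cycle.

\begin{definition}\label{def:parity}
Let $H\subseteq V$, let $\kappa\in\{0,1\}$, and let $\cS$ be a finite family of non-empty proper subsets of $V$, possibly with repetitions, such that
\begin{equation}\label{eq:odd}
  \kappa n+\sum_{S\in\cS}(|S|-1)\quad\text{is odd.}
\end{equation}
Let $F$ be the set of all edges $e$ for which
\[
  [e\in\delta(H)]+\kappa+|\{S\in\cS: e\in E[S]\}|
\]
is odd, where $[\,\cdot\,]$ is the $0/1$-indicator. The \emph{parity cut} defined by $(H,\kappa,\cS)$ is the inequality
\[
  \gamma(x):=x(F)+\sum_{S\in\cS}\sigma_x(S)\ \ge\ 1\,.
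\]
\end{definition}

\begin{lemma}\label{lem:gamma}
For every parity cut, the affine function $\gamma$ is nonnegative on $\SEP(n)$, takes integer values at the half-integral points of $\SEP(n)$, and is at least one at every tour.
\end{lemma}

\begin{proof}
Nonnegativity is clear. Writing $\chi(\cdot)$ for incidence vectors, let
\[
  \beta=2|H|+\kappa n+\sum_{S\in\cS}(|S|-1)\,,\qquad
  c=\sum_{v\in H}\chi(\delta(v))+\kappa\chi(E)+\sum_{S\in\cS}\chi(E[S])-\chi(F)\,.
\]
The degree equations imply $x(E)=n$, and hence $\gamma(x)=\beta-c^Tx$. The number $\beta$ is odd by~\eqref{eq:odd}, and all entries of $c$ are even by the definition of $F$. So $\gamma$ is integral at half-integral points and odd at integral points.
\end{proof}

The proof shows that the parity cuts without repetitions are precisely the non-trivial $\{0,\frac12\}$-cuts~\cite{CF} of the system formed by the degree equations, the equation $x(E)=n$, the inequalities $x(E[S])\le|S|-1$, and the nonnegativity constraints. They are valid for the same reason as the lifted odd-set inequalities of~\cite{FKM}: a sum of nonnegative integers is forced to be odd. The next example is due to Letchford~\cite{Letchford}.

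\begin{example}\label{ex:comb}
A \emph{domino} is a pair $(A,B)$ of disjoint non-empty sets with $A\cup B\ne V$. Take an odd number of dominoes $(A_i,B_i)$, any set $H$, and $\kappa=0$, and let $\cS$ consist of all the sets $A_i$, $B_i$, and $T_i=A_i\cup B_i$. Each domino contributes the odd number $2|T_i|-3$ to~\eqref{eq:odd}. The resulting parity cuts are the \emph{domino-parity inequalities}.

For a comb we choose $A_i=T_i\cap H$ and $B_i=T_i\setminus H$. Then $F$ consists of those edges of $\delta(H)$ that do not lie inside a tooth. If $E_i$ is the set of edges between $A_i$ and $B_i$, then
\[
  \sigma_x(A_i)+\sigma_x(B_i)+\sigma_x(T_i)=x(\delta(T_i))+x(E_i)-3\,.
\]
Therefore $\gamma(x)=x(\delta(H))+\sum_i x(\delta(T_i))-3t$, and the parity cut is~\eqref{eq:comb}.
\end{example}

\begin{remark}\label{rem:half}
By Lemma~\ref{lem:gamma}, a half-integral point $x\in\SEP(n)$ violates a parity cut if and only if $\gamma(x)=0$. For a comb this means that all sets $T_i$, $T_i\cap H$, and $T_i\setminus H$ are tight, and that every edge $e\in\delta(H)$ with $x_e>0$ lies inside a tooth.
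\end{remark}

\begin{remark}\label{rem:normal}
Each of the following operations preserves~\eqref{eq:odd} and the set $F$: deleting a singleton from $\cS$; deleting two copies of the same set from $\cS$; replacing $H$ by $V\setminus H$; replacing some $S\in\cS$ by $V\setminus S$ while replacing $H$ by $H\triangle S$ and $\kappa$ by $1-\kappa$. For the last one, note that $E[S]$, $E[V\setminus S]$, and $\delta(S)$ partition $E$.
\end{remark}

\section{Difference systems}\label{sec:difference}

The equations that a comb can enforce will turn out to have the following form.

\begin{definition}
A \emph{difference system} $\D$ consists of a set $W$ of at least three \emph{variables}, two distinguished variables $z\ne o$, and a list of \emph{quadruples} $(p,p',q,q')\in W^4$, none of which contains a variable more than twice. A \emph{solution} is a map $h:W\to\{0,1\}$ with $h(z)=0$ and $h(o)=1$ such that
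\begin{equation}\label{eq:diff}
  h(p)-h(q)=h(p')-h(q')
\end{equation}
holds over the integers for every quadruple. If~\eqref{eq:diff} is only required modulo two, we speak of a \emph{solution modulo two}.
\end{definition}

For a block configuration $\B$, let $\|\B\|$ be its size plus the total number of one-entries in its vectors. An \emph{odd selection} is a choice of subsets $Y_i\subseteq\B(i)$, all of odd cardinality, with $\sum_i\sum_{\omega\in Y_i}\omega=0$. Its \emph{size} is $\sum_i|Y_i|$. The cyclic transversals are the odd selections of size $\ell$.

\begin{lemma}\label{lem:system}
From a block configuration $\B$ one can compute in polynomial time a difference system $\D(\B)$ with $O(\|\B\|)$ variables and quadruples. Among its variables there is an \emph{element variable} $y^i_\omega$ for each $i$ and $\omega\in\B(i)$, and with $Y_i(h)=\{\omega\in\B(i):h(y^i_\omega)=1\}$ the following statements hold.
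\begin{enumerate}
  \item The map $h\mapsto(Y_1(h),\dots,Y_\ell(h))$ is a bijection between the solutions of $\D(\B)$ and the cyclic transversals of $\B$.
  \item For every solution $h$ modulo two, the sets $Y_i(h)$ form an odd selection.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\langle p=p'+q\rangle$ for the quadruple $(p,p',q,z)$, which expresses $h(p)=h(p')+h(q)$.

For each block, with element variables $y_1,\dots,y_m$, we set $u_0=z$ and $u_m=o$, introduce new variables $u_1,\dots,u_{m-1}$, and include
\[
  \langle u_j=u_{j-1}+y_j\rangle\qquad(j=1,\dots,m)\,.
\]
Over the integers, these equations are solvable if and only if exactly one $y_j$ has value one, and then the values of the $u_j$ are unique. Modulo two, they imply that an odd number of the $y_j$ have value one.

For each coordinate of $\F^d$, let $y_1,\dots,y_m$ be the element variables whose vectors have a one in that coordinate. If $m\ge1$, we set $v_0=v_m=z$, introduce new variables $v_1,\dots,v_{m-1}$ and $c_j,d_j,e_j$, and include
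\[
  \langle v_{j-1}=c_j+d_j\rangle\,,\quad
  \langle y_j=c_j+e_j\rangle\,,\quad
  \langle v_j=d_j+e_j\rangle\qquad(j=1,\dots,m)\,.
\]
For any given values of $v_{j-1}$ and $y_j$, these three equations have exactly one $0/1$-solution over the integers. It has $h(c_j)=h(v_{j-1})h(y_j)$ and $h(v_j)\equiv h(v_{j-1})+h(y_j)\pmod 2$. The latter congruence also follows if the equations only hold modulo two. So the equations for the coordinate are solvable over the integers if and only if an even number of the $y_j$ have value one, and then uniquely. Modulo two they imply the same parity condition.

Both statements follow. No variable other than $z$ is repeated within a quadruple, and $z$ occurs at most twice.
\end{proof}

Our source of hardness is the encoding of satisfiability from~\cite[Thm.~3.2]{FKM}, which we recall for formulas with three different variables per clause.

\begin{example}[\cite{FKM}]\label{ex:sat}
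Consider such a formula in which every variable occurs, and use one coordinate for each occurrence of a literal. The block of a variable consists of two vectors, which mark the occurrences that are made true by its two truth values. The block of a clause consists of the seven non-zero vectors supported on its three occurrences. A transversal is cyclic if and only if each clause picks the pattern that the variables produce on it. Thus the cyclic transversals correspond bijectively to the satisfying assignments, and $\|\B\|$ is linear in the number of clauses.
\end{example}

\section{Violated combs as cyclic transversals}\label{sec:combs}

\subsection{A half-integral point}

Let $\D$ be a difference system and let $L\ge3$ be an integer. We arrange the variables in a cyclic order in which $o$ follows $z$. The \emph{padded list} contains
\begin{itemize}
  \item two copies of each quadruple of $\D$,
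  \item $2L$ copies of the \emph{link} $(w,w,w',w')$ for each variable $w$ with successor $w'$, and
  \item one further copy $Q^\star$ of the link $(z,z,o,o)$.
\end{itemize}
Links satisfy~\eqref{eq:diff} for every $h$. Each variable $w$ occurs an even number $n_w\ge8L$ of times in the padded list. Since the quadruples other than $Q^\star$ come in identical pairs, every map $h:W\to\{0,1\}$ satisfies
\begin{equation}\label{eq:pairs}
  \sum_{(p,p',q,q')}\bigl(h(p)+h(q)\bigr)\equiv h(z)+h(o)\pmod2\,,
\end{equation}
where the sum runs over the padded list.

\begin{definition}\label{def:point}
The point $\bar x=\bar x(\D,L)$ is defined on the following nodes, each of which carries a variable as its \emph{label}.
\begin{enumerate}
  \item Each quadruple $Q=(p,p',q,q')$ of the padded list has a \emph{square} $T_Q=\{a,a',b,b'\}$, whose nodes are labeled $p,p',q,q'$ in this order. The edges $aa'$ and $bb'$ have value $1$, and the edges $ab$ and $a'b'$ have value $\frac12$. We put $A_Q=\{a,a'\}$ and $B_Q=\{b,b'\}$.
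  \item Each variable $w$ has a \emph{wire}, which is a $3$-edge-connected cubic graph that contains a triangle and has $n_w$ nodes, all labeled $w$. Its edges have value $\frac12$.
  \item A perfect matching joins the nodes of the wire of $w$ to the square nodes labeled $w$. These \emph{connectors} have value $\frac12$.
\end{enumerate}
All other edges have value $0$. The singletons and the sets $A_Q$, $B_Q$, $T_Q$ are called \emph{small}.
\end{definition}

A suitable wire is obtained from $K_4$ by repeatedly replacing a node by a triangle. The degree equations are immediate from the definition. The number $n$ of nodes is eight times the length of the padded list, so $n>12$.

\begin{lemma}\label{lem:tight}
We have $\bar x\in\SEP(n)$, and a set is tight for $\bar x$ if and only if it is small or its complement is small.
\end{lemma}

\begin{proof}
Let $d(S)=2\bar x(\delta(S))$. Small sets have $d(S)=4$. It suffices to show that if $\varnothing\ne S\subsetneq V$ has $d(S)\le4$, then $S$ or $V\setminus S$ is small.

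A wire with nodes on both sides of the cut contributes at least $3$ to $d(S)$, so at most one wire is split in this way. The cyclic order remains connected when one variable is removed. Hence, if the unsplit wires were not all on the same side, two consecutive ones would be on different sides. Their links provide at least six edge-disjoint paths between them, which contradicts $d(S)\le4$. After complementing $S$ if necessary, all unsplit wires are therefore disjoint from $S$.

For a square $T_Q$ and $U=S\cap T_Q$, the edges inside the square contribute the following amounts to $d(S)$:
\[
\begin{array}{c|c|c|c|c}
  U & \varnothing,\ T_Q & A_Q,\ B_Q & |U|\in\{1,3\} & \text{other sets of size two}\\\hline
  \text{contribution} & 0 & 2 & 3 & \ge4
\end{array}
\]

Suppose that no wire is split. Then the connectors of the square contribute another $|U|$. A square with $U\ne\varnothing$ thus contributes at least $4$ in total, with equality only if $U$ is small. So $S$ meets only one square and is small.

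Suppose that one wire is split. Then the squares and the connectors contribute at most $1$ altogether, and by the table each square has $U=\varnothing$ or $U=T_Q$. The latter is impossible, because at least two connectors of each square lead to unsplit wires. Hence $S$ is contained in the split wire. Each node of $S$ contributes $1$ through its connector, so $|S|=1$.
\end{proof}

\subsection{The violated combs}

\begin{theorem}\label{thm:bijection}
The combs violated by $\bar x(\D,L)$ correspond bijectively to the solutions of $\D$. The handle of the comb that belongs to $h$ is the set of nodes whose label $w$ has $h(w)=1$. Each of these combs is maximally violated, and each of its teeth has at most two nodes on either side of the handle.
\end{theorem}

\begin{proof}
We use the description of the violated combs in Remark~\ref{rem:half}.

\paragraph{From combs to solutions.}
Consider a violated comb with handle $H$, and let $T$ be one of its teeth. Suppose that $T$ is not small. By Lemma~\ref{lem:tight} its complement is small, and since the complement contains two further teeth, $|T|=n-4$. The tight sets $T\cap H$ and $T\setminus H$ then have complements with at least five nodes, so both are small. This gives $n-4\le8$, a contradiction.

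Thus every tooth is one of the sets $A_Q$, $B_Q$, $T_Q$. If $T_Q$ is a tooth, then $H$ divides it into two tight sets, which must be $A_Q$ and $B_Q$.

No wire edge and no connector lies inside a tooth, so none of them belongs to $\delta(H)$. Consequently, there is a map $h:W\to\{0,1\}$ such that a node labeled $w$ lies in $H$ if and only if $h(w)=1$. For $Q=(p,p',q,q')$ there are two cases.
\begin{itemize}
  \item[(i)] The set $T_Q$ is a tooth. Then $h(p)=h(p')\ne h(q)=h(q')$. As teeth are disjoint, the square contains no other tooth.
  \item[(ii)] The set $T_Q$ is not a tooth. Then $ab,a'b'\notin\delta(H)$, that is, $h(p)=h(q)$ and $h(p')=h(q')$. If $h(p)\ne h(p')$, then $aa',bb'\in\delta(H)$, so both $A_Q$ and $B_Q$ are teeth. If $h(p)=h(p')$, then neither of them is.
\end{itemize}
In both cases~\eqref{eq:diff} holds, the teeth inside $T_Q$ are determined by $h$, and their number is congruent to $h(p)+h(q)$ modulo two. Since the total number of teeth is odd, \eqref{eq:pairs} yields $h(z)\ne h(o)$. Complementing $H$ preserves~\eqref{eq:diff}, so exactly one of the two choices of the handle makes $h$ a solution. This solution determines the comb.

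\paragraph{From solutions to combs.}
Let $h$ be a solution, and define $H$ as in the statement. If $h(p)\ne h(q)$ for a quadruple $Q$, then~\eqref{eq:diff} forces $h(p')=h(p)$ and $h(q')=h(q)$, and we make $T_Q$ a tooth. If $h(p)=h(q)$, then~\eqref{eq:diff} forces $h(p')=h(q')$, and we make $A_Q$ and $B_Q$ teeth provided that $h(p)\ne h(p')$.

The teeth are disjoint and meet both sides of $H$. Their number is odd by~\eqref{eq:pairs}, and it is at least three because each copy of $(z,z,o,o)$ supplies one. All teeth and their two parts are small, and every edge of $\delta(H)$ with positive value lies inside a tooth. Hence $\gamma(\bar x)=0$.
\end{proof}

Together with Lemma~\ref{lem:system}, this gives the announced realization of cyclic transversals.

\begin{corollary}\label{cor:universal}
From every block configuration $\B$ one can compute in polynomial time a half-integral point of $\SEP(n)$, with $n=O(\|\B\|)$, whose violated combs correspond bijectively to the cyclic transversals of $\B$.
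\end{corollary}

\begin{theorem}\label{thm:main}
The comb separation problem is $\NP$-complete, even for half-integral points. Counting the violated combs is $\#\mathrm{P}$-complete. Unless the exponential time hypothesis fails, comb separation cannot be solved in time $2^{o(n)}$.
\end{theorem}

\begin{proof}
A violated comb is a certificate that can be checked in polynomial time. Example~\ref{ex:sat} and Corollary~\ref{cor:universal} give a parsimonious reduction from $3$-SAT in which $n$ is linear in the number of clauses. By the sparsification lemma~\cite{IPZ}, the exponential time hypothesis excludes algorithms for $3$-SAT that are subexponential in that number.
\end{proof}

\begin{remark}
By Theorem~\ref{thm:bijection}, hardness persists for maximally violated combs whose teeth have at most two nodes on either side of the handle. So, unless $\mathrm{P}=\NP$, the planarity assumption in~\cite{FT} cannot be dropped.
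\end{remark}

\section{Domino-parity inequalities and \texorpdfstring{$\{0,\frac12\}$}{\{0,1/2\}}-cuts}\label{sec:beyond}

At half-integral points every violated parity cut is maximally violated, and such cuts can be found in polynomial time~\cite{CFL}. The point $\bar x$ is therefore not a hard instance for the larger classes. The reason is that overlapping teeth allow a square to satisfy~\eqref{eq:diff} only modulo two, so that odd selections take the place of cyclic transversals. We will restore the distinction by moving $\bar x$ slightly towards a tour that counts the selected elements.

\subsection{Counting with a tour}

Let $\bar x=\bar x(\D,L)$. An edge of the complete graph is \emph{outer} if its ends do not lie in a common square. We say that a parity cut \emph{follows} a map $h:W\to\{0,1\}$ if the outer edges in its set $F$ are exactly those whose ends carry labels with different values under $h$. By Example~\ref{ex:comb}, the comb that belongs to a solution $h$ follows $h$.

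\begin{lemma}\label{lem:follow}
Every parity cut with $\gamma(\bar x)=0$ follows some solution of $\D$ modulo two.
\end{lemma}

\begin{proof}
All members of $\cS$ are tight, and $F$ contains no edge of positive value. By Lemma~\ref{lem:tight} and Remark~\ref{rem:normal}, we may assume without changing $F$ that $\cS$ consists of distinct sets of the form $A_Q$, $B_Q$, $T_Q$.

An outer edge $e$ then lies in $F$ if and only if $[e\in\delta(H)]+\kappa$ is odd. For $\kappa=1$, all three edges of a triangle in a wire would have to belong to $\delta(H)$, which is impossible. Hence $\kappa=0$, and no wire edge and no connector belongs to $\delta(H)$. Membership in $H$ thus depends only on the label and defines a map $h:W\to\{0,1\}$, which the parity cut follows.

For $Q=(p,p',q,q')$, none of the edges $ab$, $a'b'$, $aa'$, $bb'$ lies in $F$. Modulo two this says
\begin{align*}
  h(p)+h(q)&\equiv[T_Q\in\cS]\,, & h(p)+h(p')&\equiv[A_Q\in\cS]+[T_Q\in\cS]\,,\\
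  h(p')+h(q')&\equiv[T_Q\in\cS]\,, & h(q)+h(q')&\equiv[B_Q\in\cS]+[T_Q\in\cS]\,.
\end{align*}
The left column gives~\eqref{eq:diff} modulo two, and the right column then gives $[A_Q\in\cS]=[B_Q\in\cS]$. So the contribution of the square to~\eqref{eq:odd} is
\[
  [A_Q\in\cS]+[B_Q\in\cS]+3\,[T_Q\in\cS]\equiv h(p)+h(q)\pmod 2\,.
\]
From~\eqref{eq:odd} and~\eqref{eq:pairs} we obtain $h(z)\ne h(o)$. After complementing $H$ if necessary, $h$ is a solution modulo two.
\end{proof}

Now let $\D=\D(\B)$. Denote its element variables by $y_1,\dots,y_s$, and its remaining variables other than $z$ and $o$ by $w_1,\dots,w_k$. We fix
\[
  R=k+1\qquad\text{and}\qquad L=\max\{3,\,Rs+k+1\}\,.
\]

\begin{lemma}\label{lem:tour}
One can compute in polynomial time a tour $\tau$ with the following property. If a parity cut with $\gamma(\bar x)=0$ follows a map $h$ with $h(z)=0$ and $h(o)=1$, then
\[
  \gamma(\tau)=2R\sum_{j=1}^s h(y_j)+2k+1\,.
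\]
\end{lemma}

\begin{proof}
The tour traverses each square along the path $a,a',b',b$, whose edges have positive values in $\bar x$. All small sets will thus be tight for $\tau$.

Split the squares other than that of $Q^\star$ into pairs that belong to identical quadruples $(p,p',q,q')$. In each pair, join the two paths by the edge between their nodes $b$. This edge has the label $q$ at both ends, and the resulting path has the label $p$ at both ends. We call this path an \emph{item} with label $p$. Each wire node is an item as well, with its own label. Every label has at least $8L$ items.

Consider the cyclic word
\[
  (z\,y_1\,z\,y_2\cdots z\,y_s)^R\ (z\,w_1\,o)\,(z\,w_2\,o)\cdots(z\,w_k\,o)\ z\,\star\,o\,.
\]
Each variable occurs in it at least once and at most $L$ times. We can therefore distribute the items of each label among the occurrences of that label so that every occurrence receives at least one. Replace each occurrence by its items, in any order, and replace $\star$ by the path of $Q^\star$, which leads from a node labeled $z$ to a node labeled $o$. Joining consecutive pieces by edges yields the tour $\tau$.

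The members of $\cS$ are tight for $\bar x$, hence for $\tau$ by Lemma~\ref{lem:tight}. So $\gamma(\tau)=\tau(F)$. Edges of $\tau$ inside squares are not in $F$ because $\bar x(F)=0$, and outer edges between equal labels are not in $F$ either. It remains to count the changes of $h$ between adjacent variables of the word. Each passage $z\,y_j\,z$ contributes $2h(y_j)$, each passage $z\,w_j\,o\,z$ contributes $2$, and the closing step from $o$ to $z$ contributes $1$.
\end{proof}

\begin{proposition}\label{prop:gap}
From a block configuration $\B$ of length $\ell$ and an integer $M>\ell$, given in unary, one can compute in polynomial time a point $x^\star\in\SEP(n)$ for which the following statements hold.
\begin{enumerate}
  \item If $\B$ has a cyclic transversal, then some comb has $\gamma(x^\star)<(\ell+1)/M$.
  \item If every odd selection of $\B$ has size at least $M$, then $x^\star$ satisfies all parity cuts.
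\end{enumerate}
\end{proposition}

\begin{proof}
With $\varepsilon=1/(2RM)$, let $x^\star=(1-\varepsilon)\bar x+\varepsilon\tau$. This is a convex combination of two points of $\SEP(n)$.

\paragraph{Proof of Statement 1.}
By Lemma~\ref{lem:system} and Theorem~\ref{thm:bijection}, there is a comb with $\gamma(\bar x)=0$ that follows a solution $h$ with $\sum_jh(y_j)=\ell$. Lemma~\ref{lem:tour} and $2k+1<2R$ give
\[
  \gamma(x^\star)=\varepsilon\,(2R\ell+2k+1)<(\ell+1)/M\,.
\]

\paragraph{Proof of Statement 2.}
Consider any parity cut. If $\gamma(\bar x)\ne0$, then Lemma~\ref{lem:gamma} gives $\gamma(\bar x)\ge1$ and $\gamma(\tau)\ge1$, hence $\gamma(x^\star)\ge1$. If $\gamma(\bar x)=0$, then by Lemma~\ref{lem:follow} the cut follows a solution $h$ modulo two. By Lemma~\ref{lem:system}, the sum $\sum_jh(y_j)$ is the size of an odd selection, so it is at least $M$. Lemma~\ref{lem:tour} now yields $\gamma(x^\star)=\varepsilon\gamma(\tau)\ge\varepsilon\cdot2RM=1$.
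\end{proof}

If $\B$ has no cyclic transversal, then every odd selection has size greater than $\ell$. Choosing $M=\ell+1$ and using Example~\ref{ex:sat}, we conclude the following.

\begin{theorem}\label{thm:between}
It is $\NP$-hard to distinguish points of $\SEP(n)$ that violate a comb inequality from points that satisfy all parity cuts. Hence separation is $\NP$-hard for every class of parity cuts that contains the comb inequalities. In particular, it is $\NP$-hard for the domino-parity inequalities and for the $\{0,\frac12\}$-cuts of the subtour polytope.
\end{theorem}

\begin{corollary}
Optimizing a linear function over the points of $\SEP(n)$ that satisfy all comb inequalities is $\NP$-hard under Turing reductions. The same holds with domino-parity inequalities or $\{0,\frac12\}$-cuts in place of comb inequalities.
\end{corollary}

\begin{proof}
Deleting two equal dominoes or two equal sets does not increase $\gamma$ on $\SEP(n)$. So each of the three polytopes is described by inequalities with integer coefficients of absolute value $2^{O(n)}$. For such polytopes, separation reduces to optimization in polynomial time~\cite[Thm.~6.4.9]{GLS}.
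\end{proof}

\subsection{Almost maximal violation}

An instance of \emph{label cover} consists of a bipartite multigraph, a finite alphabet $\Sigma$, and a map $\pi_e:\Sigma\to\Sigma$ for each edge $e$. An assignment of symbols to the nodes satisfies $e$ if $\pi_e$ sends the symbol at the left end of $e$ to the symbol at its right end. We use the following consequence of the PCP theorem~\cite{ALMSS} and the parallel repetition theorem~\cite{Raz}. For every integer $K\ge2$ there is an alphabet for which it is $\NP$-hard to distinguish instances in which all edges can be satisfied from instances in which at most a $1/K$ fraction can be satisfied.

The next lemma adapts the argument of Arora, Babai, Stern, and Sweedyk~\cite{ABSS} for the nearest codeword problem to block configurations.

\begin{lemma}\label{lem:labelcover}
For every integer $K\ge2$ it is $\NP$-hard to distinguish block configurations of length $\ell$ that have a cyclic transversal from those in which every odd selection has size at least $K\ell$.
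\end{lemma}

\begin{proof}
Take an instance of label cover, double each of its edges, and let $\ell$ be the resulting number of edges. For each pair of distinct edges with a common left end, introduce one \emph{left coordinate} per symbol. In the same way, introduce \emph{right coordinates} for each pair with a common right end.

The block of an edge $e$ contains one vector for each $\alpha\in\Sigma$. For all pairs that involve $e$, this vector has a one in the left coordinate of $\alpha$ and in the right coordinate of $\pi_e(\alpha)$, whenever these exist. All other entries are zero. The vectors of a block are distinct because of the doubling. An assignment that satisfies all edges yields a cyclic transversal.

Conversely, view an odd selection as a family of sets $Y_e\subseteq\Sigma$. The left coordinates show that $Y_e$ depends only on the left end of $e$. The right coordinates show that the set $Z_e$ of symbols with an odd number of $\pi_e$-preimages in $Y_e$ depends only on the right end. As $|Y_e|$ is odd, $Z_e$ is not empty.

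Give each node a uniformly random symbol from its set, independently. Every symbol of $Z_e$ has a preimage in $Y_e$, so $e$ is satisfied with probability at least $1/|Y_e|$. By convexity, the expected fraction of satisfied edges is at least $\ell/\sum_e|Y_e|$. If no assignment satisfies more than a $1/K$ fraction, then $\sum_e|Y_e|\ge K\ell$.
\end{proof}

\begin{theorem}\label{thm:approx}
For every fixed $0<\eta<1$ it is $\NP$-hard to distinguish points of $\SEP(n)$ that violate some comb inequality~\eqref{eq:comb} by more than $1-\eta$ from points that satisfy all parity cuts.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:labelcover} with $K=\lceil2/\eta\rceil$, and then Proposition~\ref{prop:gap} with $M=K\ell$. If there is a cyclic transversal, some comb has $\gamma(x^\star)<(\ell+1)/(K\ell)\le\eta$. In the other case, $x^\star$ satisfies all parity cuts.
\end{proof}

\begin{remark}
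For $\eta=0$, read as maximal violation, the two cases can be distinguished in polynomial time by the algorithm of~\cite{CFL}. Theorem~\ref{thm:approx} shows that, unless $\mathrm{P}=\NP$, this cannot be extended to any fixed $\eta>0$.
\end{remark}

\section{Conclusions}

The violated combs of a half-integral point can represent the cyclic transversals of an arbitrary block configuration. This makes comb separation $\NP$-complete. Passing to domino-parity inequalities or $\{0,\frac12\}$-cuts removes the difficulty at half-integral points, but it returns as soon as a single tour is mixed in. We close with three questions that our results leave open.

The first concerns planar support graphs. For these, a violated domino-parity inequality can be found efficiently~\cite{Letchford}, but it need not be a comb inequality. We do not know whether exact comb separation is hard in the planar case.

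Second, the points constructed here are not vertices of $\SEP(n)$. A cutting plane algorithm starts from a vertex, so it would be interesting to know whether hardness persists under that restriction.

Finally, one may ask how far the negative case of Theorem~\ref{thm:between} can be strengthened. Natural candidates are the clique tree inequalities and the full first Chv\'atal closure of the subtour polytope. It cannot be strengthened to membership in the traveling salesman polytope unless $\NP=\mathrm{coNP}$, since that membership has a short certificate.

\end{document}
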